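\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathbf m}
\newcommand{\W}{\mathbf W}
\newcommand{\w}{\mathsf w}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\title{A lower bound for the correlation length exponent\\ of the three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\xi(\beta)$ be the correlation length of the nearest-neighbour Ising model on $\Z^3$ at inverse temperature $\beta<\beta_c$. We prove that $\xi(\beta)\ge c\,(\beta_c-\beta)^{-4/7}$ near $\beta_c$, so that the exponent $\nu$ cannot take its mean-field value $1/2$. For the Ising chain with couplings of order $|x-y|^{-1-\alpha}$, $\frac12<\alpha<1$, we prove that the susceptibility exponent is at least $\frac{4\alpha}{2\alpha+1}>1$. Both results come from one estimate, valid on any finite graph, on the probability that two random currents started at neighbouring sites avoid each other.
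\end{abstract}

\section{Introduction}

Let $(J_{x,y})_{x,y\in\Z^d}$ be nonnegative, symmetric and translation invariant, with $J_{x,x}=0$ and $\sum_yJ_{0,y}<\infty$. For a finite set $\Lambda\subset\Z^d$ and $\beta>0$, the Ising model is the probability measure on $\{-1,1\}^\Lambda$ proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{x,y}\sigma_x\sigma_y\Big).
\]
Denote by $S_\Lambda(x,y)$ the expectation of $\sigma_x\sigma_y$, and by $S(x,y)$ its increasing limit as $\Lambda\uparrow\Z^d$. The susceptibility and the critical point are
\[
\chi(\beta):=\sum_{x\in\Z^d}S(0,x),\qquad \beta_c:=\sup\{\beta:\chi(\beta)<\infty\}.
\]
By Aizenman, Barsky and Fern\'andez \cite{ABF}, $\beta_c$ is also the threshold for spontaneous magnetisation.

Our main example is the nearest-neighbour model in dimension $d\ge2$, for which $J_{x,y}=1$ if $x$ and $y$ are adjacent and $J_{x,y}=0$ otherwise. Its correlation length is defined by
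\[
\frac1{\xi(\beta)}:=-\lim_{n\to\infty}\frac1n\log S(0,ne_1).
\]
One expects that $\chi(\beta)=(\beta_c-\beta)^{-\gamma+o(1)}$ and $\xi(\beta)=(\beta_c-\beta)^{-\nu+o(1)}$ as $\beta\uparrow\beta_c$. The mean-field bounds
\begin{equation}\label{MF}
\gamma\ge1,\qquad \nu\ge\tfrac12
\end{equation}
go back to Glimm and Jaffe \cite{GJ}, see also \cite{A82,Sokal}. They are equalities when $d\ge4$. For $\gamma$ this is due to Aizenman \cite{A82} and Aizenman and Graham \cite{AG}, and for $\nu$ we refer to Duminil-Copin and Panis \cite{DCP} and Panis \cite{P26}. When $d=2$, the exact solution gives $\gamma=7/4$ and $\nu=1$.

When $d=3$, the numerical values are $\gamma\approx1.237$ and $\nu\approx0.630$ (see \cite{KPSV}), and it is an old problem to prove that the exponents differ from their mean-field values. Duminil-Copin and Panis \cite{DCP} showed that the bubble diagram $\sum_xS(0,x)^2$ diverges at $\beta_c$, so the standard sufficient condition for mean-field behaviour fails. See also \cite{OneArm} for recent progress on the one-arm probability. To our knowledge, neither bound in \eqref{MF} has been improved on $\Z^3$.

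Our main result improves the second one.

\begin{theorem}\label{t:nn}
Consider the nearest-neighbour model on $\Z^d$, $d\ge2$. There is $c>0$ such that for all $\beta\in[\beta_c/2,\beta_c)$,
\begin{equation}\label{main}
\chi(\beta)^2\,\xi(\beta)^d\ge c\,(\beta_c-\beta)^{-4}.
\end{equation}
In dimension $d=3$, there is $c'>0$ such that for the same values of $\beta$,
\begin{equation}\label{main3}
\xi(\beta)\ge c'\,(\beta_c-\beta)^{-4/7}.
\end{equation}
\end{theorem}

The same question arises for Dyson's long-range chain. Assume that $d=1$ and that for some $c_0,C_0>0$,
\begin{equation}\label{hyp-J}
c_0|x-y|^{-1-\alpha}\le J_{x,y}\le C_0|x-y|^{-1-\alpha},\qquad x\ne y,
\end{equation}
where $0<\alpha<1$. Then $\beta_c<\infty$ by \cite{Dyson}. Fisher, Ma and Nickel \cite{FMN} predicted that $\gamma>1$ exactly when $\alpha>1/2$. For the pure power law, Aizenman and Fern\'andez \cite{AF88} proved that $\gamma=1$ when $\alpha\le1/2$, see also Panis \cite{P23}. We obtain the other half of this prediction.

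\begin{theorem}\label{t:lr}
Assume \eqref{hyp-J} with $\frac12<\alpha<1$. There is $c>0$ such that for all $\beta\in[\beta_c/2,\beta_c)$,
\[
\chi(\beta)\ge c\,(\beta_c-\beta)^{-\frac{4\alpha}{2\alpha+1}}.
\]
\end{theorem}

\begin{remark}
(i) In terms of exponents, \eqref{main} reads $2\gamma+d\nu\ge4$, which is an equality when $d=4$. On $\Z^3$ it gives $\nu\ge4/7\approx0.571$, and it shows that $\gamma=1$ would force $\nu\ge2/3$. We do not prove that $\gamma>1$ on $\Z^3$, nor that the exponents exist.

(ii) For percolation and for disordered systems, the mean-field value of $\nu$ is excluded in three dimensions by the inequality $\nu\ge2/d$ of Chayes, Chayes, Fisher and Spencer \cite{CCFS}. According to the numerical values, that inequality is false for the pure Ising model on $\Z^3$.

(iii) The closest earlier result to Theorem \ref{t:lr} is due to Slade \cite{Slade}. It treats a weakly coupled long-range $\varphi^4$ model with $\varepsilon:=2\alpha-d>0$ small, and for $d=1$ it gives $\gamma=1+\frac23\varepsilon+O(\varepsilon^2)$. Our bound equals $1+\frac{\varepsilon}{2+\varepsilon}$ and needs neither a small parameter nor reflection positivity. Non-perturbative results for long-range percolation were obtained by Hutchcroft \cite{Hutch}. \hfill$\Box$
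\end{remark}

Both theorems follow from an upper bound on the derivative of the two-point function. Let $\Lambda$ be any finite set, with arbitrary symmetric couplings $K_{u,v}=\beta J_{u,v}\ge0$, and put $\kappa:=\max_u\sum_vK_{u,v}$. A random current with sources $x$ and $u$ is a random multigraph on $\Lambda$ which connects $x$ to $u$; the definition is recalled in Section \ref{s:currents}. Take two independent currents $\n_1$ and $\n_2$, with sources $x,u$ and $v,y$ respectively, and let
\[
N(x,u;v,y):=S_\Lambda(x,u)\,S_\Lambda(v,y)\;\mathbb P\big(u\text{ and }v\text{ are not connected in }\n_1+\n_2\big).
\]
Then
\begin{equation}\label{deriv}
\beta\frac{\partial}{\partial\beta}S_\Lambda(x,y)=\sum_{u,v\in\Lambda}K_{u,v}\,N(x,u;v,y).
\end{equation}
Bounding the probability by $1$ leads to \eqref{MF}, and Aizenman and Graham \cite{AG} bounded it from below in terms of the bubble diagram. We need to show that it is small. This is the content of the next theorem, in which the weight $\psi$ and the sets $B_v$ only serve to localise the estimate.

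\begin{theorem}\label{t:inter}
Let $\psi:\Lambda^2\to[0,\infty)$, let $(B_v)_{v\in\Lambda}$ be subsets of $\Lambda$, and let $f:\Lambda^4\to[0,\infty)$ satisfy
\begin{equation}\label{hyp-f}
f(x,u,v,y)\le\min\{\psi(x,u),\psi(x,y)\}\,1_{\{y\in B_v\}}.
\end{equation}
Denote by $B^*_y$ the union of those sets $B_v$ which contain $y$, and put
\[
a:=\max_v\sum_{y\in B_v}S_\Lambda(v,y),\qquad b:=\max_y\sum_{z,t\in B_y^*}S_\Lambda(z,t).
\]
Then
\[
\sum_{x,u,v,y}K_{u,v}\,N(x,u;v,y)\,f(x,u,v,y)\le\kappa^{3/4}e^{\kappa/4}\,(ab)^{1/4}\sum_{x,y}\psi(x,y)S_\Lambda(x,y).
\]
\end{theorem}

\begin{remark}
Let $V_\Lambda:=\sum_{x,y\in\Lambda}S_\Lambda(x,y)$ and $\chi_\Lambda:=\max_x\sum_yS_\Lambda(x,y)$. Taking $f=\psi=1$ and $B_v=\Lambda$, we get from \eqref{deriv} that every finite Ising ferromagnet satisfies
\begin{equation}\label{V}
\beta\frac{\partial V_\Lambda}{\partial\beta}\le\kappa^{3/4}e^{\kappa/4}\,\chi_\Lambda^{1/4}\,V_\Lambda^{5/4}.
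\end{equation}
On a torus of side $L$, this says that the non-intersection probability is on average at most $C(L^d/\chi_\Lambda^2)^{1/4}$. If $\chi_\Lambda$ is of order $L^2$, this bound is a negative power of $L$ exactly when $d<4$. \hfill$\Box$
\end{remark}

Theorem \ref{t:inter} is an analogue of a result of Bai and Hu \cite{BH} on the capacity of a branching random walk. They reduce their problem to an escape estimate: below the critical dimension, a walk started next to an independent random set is unlikely to avoid it (\cite[Theorem 1.2]{BH}). They also use the identity which writes a hitting probability as a sum of escape probabilities (\cite[(2.1)]{BH}). In our setting the two independent objects are the backbone of one current and the cluster of a sum of two other currents.

The escape estimate of \cite{BH} is proved by iteration over scales, using the branching property, for which we have no substitute on $\Z^3$. We work instead with an inequality which resembles that identity. We split a hitting probability, which is at most $1$, according to the first intersection point (Lemma \ref{l:first}), and then apply H\"older's inequality. Lawler \cite{Lawler88,Lawler91} used this device to bound the exponent of the loop-erased random walk.

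What prevents a direct application is that the decomposition involves three currents, whereas $N$ involves two. The new step is Lemma \ref{l:mean}: the escape probability in $N$ is at most the geometric mean of two others, and both of them occur in the decomposition.

\medskip
The paper has three further sections:

$\bullet$ Section \ref{s:pre} recalls what we need on correlation functions and random currents;

$\bullet$ Section \ref{s:admit} deduces Theorems \ref{t:nn} and \ref{t:lr} from Theorem \ref{t:inter};

$\bullet$ Section \ref{s:inter} studies the intersections between a backbone and an independent cluster, and proves Theorem \ref{t:inter}.

\medskip
We write $|x|$ for the supremum norm. The constants $c,C>0$ depend only on $d$ and $J$, and may vary from line to line.

\section{Preliminaries}\label{s:pre}

\subsection{Correlation functions in $\Z^d$}

We use repeatedly the inequalities of Griffiths \cite{Griffiths,KS}: in a finite Ising ferromagnet, the expectation of a product of spins is nonnegative and nondecreasing in each coupling. In particular $S_\Lambda\le S$, and $\chi$ and $\xi$ are nondecreasing in $\beta$.

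\begin{fact}[\cite{A82,ABF}]\label{f:sharp}
The function $\chi$ is continuous on $(0,\beta_c)$ and tends to infinity as $\beta\uparrow\beta_c$. For the nearest-neighbour model and $0<\beta<\beta_c$, we have $0<\xi(\beta)<\infty$ and $S(0,x)$ decays exponentially in $|x|$.
\end{fact}

Reflection positivity enters only through the next fact.

\begin{fact}\label{f:RP}
Consider the nearest-neighbour model with $0<\beta<\beta_c$.

(i) (Infrared bound, \cite{FSS,Sokal}.) If $d=3$, then $S(0,x)\le C/(1+|x|)$ for all $x$.

(ii) (Spectral representation, \cite[Proposition 5.3]{ADC}.) For any finitely supported $\phi:\Z^{d-1}\to\mathbb R$, there is a finite positive measure $\mu$ on $[0,e^{-1/\xi(\beta)}]$ such that
\[
\sum_{x',y'\in\Z^{d-1}}\phi(x')\phi(y')\,S\big((0,x'),(n,y')\big)=\int\lambda^n\,\mu(d\lambda),\qquad n\ge0.
\]
\end{fact}

The following consequence is standard.

\begin{lemma}\label{l:moment}
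For the nearest-neighbour model and $\beta\in[\beta_c/2,\beta_c)$,
\begin{equation}\label{moment}
\sum_x|x|^{d+1}S(0,x)\le C\,\xi(\beta)^{d+1}\chi(\beta).
\end{equation}
If $d=3$, we also have $\chi(\beta)\le C\,\xi(\beta)^2$.
\end{lemma}

\begin{proof}
Let $G(n):=\sum_{y'\in\Z^{d-1}}S(0,(n,y'))$. Apply Fact \ref{f:RP} (ii) to the indicator of a box, divide by its volume and let the box increase to $\Z^{d-1}$. This gives $G(n+1)\le e^{-1/\xi}G(n)$ for $n\ge0$. Hence
\[
n^{d+1}G(n)\le n^{d+1}e^{-n/(2\xi)}\,G(\lfloor n/2\rfloor)\le C\xi^{d+1}G(\lfloor n/2\rfloor).
\]
Summing over $n$ and using the symmetry between the coordinates, we get \eqref{moment}.

By \eqref{moment} and Markov's inequality, the sites with $|x|\le C\xi$ contribute at least half of $\chi$. When $d=3$, Fact \ref{f:RP} (i) then gives $\chi\le C(1+\xi)^2$. We conclude because $\xi\ge\xi(\beta_c/2)>0$.
\end{proof}

\subsection{Random currents on a finite graph}\label{s:currents}

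Fix a finite set $\Lambda$ and couplings $K$ as in the introduction. Let $E$ be the set of pairs $e=\{u,v\}$ with $K_e>0$, and write $\sigma_e:=\sigma_u\sigma_v$. For $U\subset\Lambda$, let $E(U)$ be the set of edges with both ends in $U$.

A current on $F\subset E$ is a map $\n:F\to\{0,1,2,\dots\}$. Its weight is $\w(\n):=\prod_eK_e^{\n_e}/\n_e!$. Its set of sources $\partial\n$ consists of the vertices $u$ for which $\sum_{e\ni u}\n_e$ is odd. We write $xy$ for the set $\{x\}\triangle\{y\}$, which is empty if $x=y$. Let
\[
Z_F^A:=\sum_{\n\text{ on }F:\ \partial\n=A}\w(\n),\qquad Z_F:=Z_F^\emptyset=2^{-|\Lambda|}\sum_\sigma\exp\Big(\sum_{e\in F}K_e\sigma_e\Big).
\]
The two-point function of the model with edge set $F$ is $S_F(x,y)=Z_F^{xy}/Z_F$. For $U\subset\Lambda$ we put $S_U(x,y):=S_{E(U)}(x,y)$ if $x,y\in U$, and $S_U(x,y):=0$ otherwise.

For $H\subset F$, the ratio $Z_F/Z_{F\setminus H}$ is the expectation of $\prod_{e\in H}(\cosh K_e+\sigma_e\sinh K_e)$ in the model with edge set $F\setminus H$. Expanding the product and using Griffiths' inequalities, we get
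\begin{equation}\label{ratio}
1\le\frac{Z_{F'}}{Z_{F'\setminus H}}\le\frac{Z_F}{Z_{F\setminus H}}\le\exp\Big(\sum_{e\in H}K_e\Big),\qquad H\subset F'\subset F.
\end{equation}

A random current with sources $A$ is sampled proportionally to $\w$ among the currents on $E$ with $\partial\n=A$. It will be convenient to use, for pairs of currents on $E$, the measure
\[
\W^{A,B}[\mathcal E]:=\frac1{Z_E^2}\sum_{\partial\n_1=A,\ \partial\n_2=B}\w(\n_1)\w(\n_2)\,1_{\mathcal E}(\n_1,\n_2).
\]
The total mass of $\W^{xy,zt}$ is $S_\Lambda(x,y)S_\Lambda(z,t)$. We write $u\leftrightarrow v$ if $u$ and $v$ are connected by edges on which $\n_1+\n_2>0$, and $\cC(v)$ for the set of vertices connected to $v$. Thus
\[
N(x,u;v,y)=\W^{xu,vy}[u\not\leftrightarrow v]=N(y,v;u,x).
\]

\begin{fact}[Switching lemma, Aizenman \cite{A82}]\label{f:switch}
For any vertices, not necessarily distinct,
\begin{equation}\label{switch}
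\W^{zt,\emptyset}[v\leftrightarrow z]=S_\Lambda(z,v)S_\Lambda(v,t).
\end{equation}
Moreover, the fourth joint cumulant of $\sigma_x,\sigma_u,\sigma_v,\sigma_y$ equals $-2\,\W^{xu,vy}[u\leftrightarrow v]$.
\end{fact}

The covariance of $\sigma_x\sigma_y$ and $\sigma_u\sigma_v$ is the sum of this cumulant, of $S_\Lambda(x,u)S_\Lambda(v,y)$ and of $S_\Lambda(x,v)S_\Lambda(u,y)$. As the cumulant is symmetric in $u$ and $v$, we obtain
\begin{equation}\label{derivK}
\frac{\partial S_\Lambda(x,y)}{\partial K_{u,v}}=N(x,u;v,y)+N(x,v;u,y),
\end{equation}
and \eqref{deriv} follows.

\section{Proof of Theorems \ref{t:nn} and \ref{t:lr} by admitting Theorem \ref{t:inter}}\label{s:admit}

In this section the inverse temperature lies in $[\beta_c/2,\beta_c)$, so that $\kappa$ and $1/\beta$ are bounded by constants.

\subsection{Nearest-neighbour model: proof of Theorem \ref{t:nn}}

Let $p:=d+1$ and $R\ge1$. Define
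\[
\psi(x):=\Big(1+\frac{|x|}R\Big)^p,\qquad M(\beta):=\sum_x\psi(x)S(0,x).
\]
By Fact \ref{f:sharp}, $M$ is finite on $(0,\beta_c)$, and $M\ge\chi$ tends to infinity at $\beta_c$. The reason for introducing $M$ is that it satisfies a closed differential inequality.

\begin{lemma}\label{l:ODE}
There is a constant $C$, independent of $R$, such that for all $\beta\in[\beta_c/2,\beta_c)$,
\[
M(\beta)^{-1/2}\le C\,R^{d/4}\,(\beta_c-\beta).
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be a box and $M_\Lambda:=\sum_{x,y\in\Lambda}\psi(x-y)S_\Lambda(x,y)$. By \eqref{deriv} and the symmetry $N(x,u;v,y)=N(y,v;u,x)$,
\begin{equation}\label{half}
\beta\frac{\partial M_\Lambda}{\partial\beta}\le2\sum_{x,u,v,y}K_{u,v}\,N(x,u;v,y)\,\psi(x-y)\,1_{\{|y-v|\le|x-u|\}}.
\end{equation}
In a nonzero term of this sum, $u$ and $v$ are adjacent and $|x-y|\le2|x-u|+1$. Since $R\ge1$, it follows that $\psi(x-y)\le2^p\psi(x-u)$.

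We split the sum according to $|y-v|$. Let
\[
B_v^0:=\{y\in\Lambda:|y-v|\le R\},\qquad B_v^k:=\{y\in\Lambda:2^{k-1}R<|y-v|\le2^kR\},\quad k\ge1.
\]
For each $k\ge0$, the function
\[
f_k(x,u,v,y):=2^{-p}\,\psi(x-y)\,1_{\{|u-v|=1,\ |y-v|\le|x-u|,\ y\in B_v^k\}}
\]
satisfies \eqref{hyp-f} with the weight $(x,y)\mapsto\psi(x-y)$ and the sets $B_v^k$. Denote by $a_k$ and $b_k$ the corresponding constants in Theorem \ref{t:inter}.

For $y\in B^k_v$ we have $\psi(y-v)\ge2^{(k-1)p}$. Moreover, any set $B_v^k$ which contains $y$ lies within distance $2^{k+1}R$ of $y$. Therefore
\[
a_k\le2^{-(k-1)p}M,\qquad b_k\le(2^{k+2}R+1)^d\chi\le C\,2^{kd}R^dM.
\]
As $p>d$, we get $\sum_k(a_kb_k)^{1/4}\le CR^{d/4}M^{1/2}$. By \eqref{half} and Theorem \ref{t:inter},
\[
\frac{\partial}{\partial\beta}\log M_\Lambda\le C\,R^{d/4}M^{1/2}.
\]

By monotonicity in the volume and translation invariance, $M_\Lambda/|\Lambda|\to M$ as $\Lambda\uparrow\Z^d$. Hence, for $\beta_c/2\le\beta_1<\beta_2<\beta_c$,
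\[
0\le\log M(\beta_2)-\log M(\beta_1)\le C\,R^{d/4}\int_{\beta_1}^{\beta_2}M(s)^{1/2}\,ds.
\]
So $M$ is locally Lipschitz and $(M^{-1/2})'\ge-CR^{d/4}$ almost everywhere. We integrate this inequality from $\beta$ to $\beta_c$, where $M^{-1/2}$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nn}]
Fix $\beta\in[\beta_c/2,\beta_c)$ and take $R:=1+\xi(\beta)\le C\xi(\beta)$. By \eqref{moment}, $M(\beta)\le C\chi(\beta)$. Lemma \ref{l:ODE} then gives
\[
\chi(\beta)^{-1/2}\le C\,\xi(\beta)^{d/4}(\beta_c-\beta),
\]
which is \eqref{main}. When $d=3$, we insert the bound $\chi\le C\xi^2$ of Lemma \ref{l:moment} and get $\xi(\beta)^7\ge c(\beta_c-\beta)^{-4}$. This is \eqref{main3}.
\end{proof}

\subsection{Long-range chain: proof of Theorem \ref{t:lr}}

Here the moment of order $d+1$ is infinite, and we use \eqref{V} instead. We first check that an interval of length of order $\chi^{1/\alpha}$ already carries the susceptibility.

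\begin{lemma}\label{l:interval}
Assume \eqref{hyp-J}. There is $C_1>0$ such that for any $\beta<\beta_c$ and any interval $\Lambda$ with $n$ sites,
\[
n\chi-C_1\,n^{1-\alpha}\chi^2\le V_\Lambda\le n\chi.
\]
\end{lemma}

\begin{proof}
The upper bound follows from $S_\Lambda\le S$. For the lower bound, let $\Lambda'\supset\Lambda$ be finite, and multiply the couplings between $\Lambda$ and $\Lambda'\setminus\Lambda$ by $s\in[0,1]$. Consider the sum of the two-point function of this model over $x\in\Lambda$ and $y\in\Lambda'$. At $s=0$ it equals $V_\Lambda$. By \eqref{derivK} and the bound $N(x,u;v,y)\le S(x,u)S(v,y)$, its derivative in $s$ is at most
\[
2\beta\chi^2\sum_{u\in\Lambda,\,v\notin\Lambda}J_{u,v}\le C_1\,n^{1-\alpha}\chi^2,
\]
where we used \eqref{hyp-J} and $\alpha<1$. At $s=1$, the sum tends to $n\chi$ as $\Lambda'\uparrow\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lr}]
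Fix $\beta\in[\beta_c/2,\beta_c)$ and write $\chi=\chi(\beta)\ge1$. By Fact \ref{f:sharp}, there is $\beta_1\in(\beta,\beta_c)$ with $\chi(\beta_1)=4\chi$. Let $\Lambda$ be an interval with $n:=\lceil(8C_1\chi)^{1/\alpha}\rceil$ sites. By Lemma \ref{l:interval},
\[
V_\Lambda(\beta_1)\ge2n\chi,\qquad V_\Lambda(\beta)\le n\chi.
\]
On $[\beta,\beta_1]$ we have $\chi_\Lambda\le4\chi$ and $V_\Lambda\le4n\chi$. Integrating \eqref{V} over this interval, we obtain
\[
n\chi\le C\,(\beta_c-\beta)\,n^{5/4}\chi^{3/2}.
\]
Hence $\beta_c-\beta\ge c\,\chi^{-1/2}n^{-1/4}\ge c\,\chi^{-\frac{2\alpha+1}{4\alpha}}$, as claimed.
\end{proof}

\section{Intersection probabilities}\label{s:inter}

We now prove Theorem \ref{t:inter}, in the setting of Section \ref{s:currents}. For $T\subset\Lambda$ and $v\notin T$, consider the following two ways of going from $v$ to $y$ while avoiding $T$:
\begin{equation}\label{qQ}
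q_T(v,y):=\W^{\emptyset,vy}\big[\cC(v)\cap T=\emptyset\big],\qquad Q_T(v,y):=S_{\Lambda\setminus T}(v,y).
\end{equation}
In $q_T$, two currents on the whole graph happen to give a cluster which misses $T$. In $Q_T$, the set $T$ is deleted from the graph. Both quantities vanish if $y\in T$.

We shall take for $T$ the backbone of the current with sources $x,u$, which is defined in Section \ref{s:backbone}. In Section \ref{s:mean} we bound $N$ by an average of $\sqrt{q_TQ_T}$. In Section \ref{s:first} we bound an average of $q_T^2Q_T$. The two estimates are combined in Section \ref{s:end}.

\subsection{Some properties of the backbone}\label{s:backbone}

The construction below is taken from \cite{A82,AF86}. Fix a total order on $E$. Let $\omega=(\omega_0,\dots,\omega_k)$ be a walk with edges $e_i=\{\omega_{i-1},\omega_i\}\in E$. Define the sets of inspected edges by $I_0:=\emptyset$ and
\[
I_i:=I_{i-1}\cup\{e\in E:\ e\ni\omega_{i-1},\ e\le e_i\},\qquad1\le i\le k.
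\]
We call $\omega$ admissible if $e_i\notin I_{i-1}$ for all $i$, and we write $\bar\omega:=I_k$. Observe that every edge of $\bar\omega$ contains one of $\omega_0,\dots,\omega_{k-1}$. For an admissible walk, let
\[
\rho(\omega):=\frac{Z_{E\setminus\bar\omega}}{Z_E}\,\prod_{i=1}^k\sinh K_{e_i}\prod_{e\in\bar\omega\setminus\{e_1,\dots,e_k\}}\cosh K_e.
\]
Let $\cP(x,u)$ be the set of admissible walks from $x$ to $u$ which visit $u$ only at their end. In particular, $\cP(x,x)$ consists of the trivial walk. We use the same letter for a walk and for its set of vertices.

Let $\n$ be a current with $\partial\n=xy$. Start from $x$ and, until $y$ is reached, leave the present vertex along the smallest edge which is not yet inspected and on which $\n$ is odd. Such an edge exists by parity, since the only inspected odd edges are those already traversed. The resulting walk $\Gamma(\n)\in\cP(x,y)$ is the backbone of $\n$.

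\begin{lemma}\label{l:backbone}
(i) Let $\omega=(\omega_0,\dots,\omega_k)$ be admissible, with $\omega_0=x$ and $y\notin\{\omega_0,\dots,\omega_{k-1}\}$. Put $F:=E\setminus\bar\omega$. For any nonnegative function $g$ of a current on $F$,
\[
\frac1{Z_E}\sum_{\substack{\partial\n=xy\\ \Gamma(\n)\text{ begins with }\omega}}\w(\n)\,g(\n|_F)=\frac{\rho(\omega)}{Z_F}\sum_{\substack{\m\text{ on }F\\ \partial\m=\omega_ky}}\w(\m)\,g(\m).
\]
In particular, $\sum_{\pi\in\cP(x,u)}\rho(\pi)=S_\Lambda(x,u)$.

(ii) Let $\pi\in\cP(x,u)$ and $v\notin\pi$ with $K_{u,v}>0$. The walk $\pi v$, obtained by adding a step from $u$ to $v$, is admissible, and $\rho(\pi v)\ge e^{-\kappa}K_{u,v}\,\rho(\pi)$.
\end{lemma}

\begin{proof}
(i) The backbone begins with $\omega$ if and only if $\n$ is odd on $e_1,\dots,e_k$ and even on the other edges of $\bar\omega$. In that case $\partial\n=xy$ is equivalent to $\partial(\n|_F)=\omega_ky$. Summing over the values of $\n$ on $\bar\omega$ produces the hyperbolic factors in $\rho(\omega)$. For the last assertion, take $y=u$ and $g=1$.

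(ii) The edge $\{u,v\}$ is not in $\bar\pi$, because $\pi$ takes no step from $u$ or from $v$. So $\pi v$ is admissible. The edges of $\overline{\pi v}\setminus\bar\pi$ all contain $u$, hence $Z_{E\setminus\overline{\pi v}}\ge e^{-\kappa}Z_{E\setminus\bar\pi}$ by \eqref{ratio}. The new hyperbolic factors have a product at least $\sinh K_{u,v}\ge K_{u,v}$.
\end{proof}

\subsection{A comparison between three escape probabilities}\label{s:mean}

Given the backbone of $\n_1$, the rest of $\n_1$ lives on a smaller graph, while $\n_2$ lives on the whole graph. This situation is halfway between the two in \eqref{qQ}.

\begin{lemma}\label{l:mean}
For all $x,u,v,y\in\Lambda$,
\[
N(x,u;v,y)\le\sum_{\pi\in\cP(x,u):\ v\notin\pi}\rho(\pi)\sqrt{q_\pi(v,y)\,Q_\pi(v,y)}.
\]
\end{lemma}

\begin{proof}
We decompose $N$ according to the backbone $\pi$ of $\n_1$. Let $F:=E\setminus\bar\pi$ and $\m:=\n_1|_F$. All vertices of $\pi$ are connected to $u$ in $\n_1$. Therefore, if $u\not\leftrightarrow v$, then $v\notin\pi$ and the cluster of $v$ in $\m+\n_2$ does not meet $\pi$. By Lemma \ref{l:backbone} (i), $N(x,u;v,y)\le\sum_\pi\rho(\pi)D_\pi$, where
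\[
D_\pi:=\frac1{Z_FZ_E}\sum_{\substack{\m\text{ on }F\\ \partial\m=\emptyset}}\ \sum_{\substack{\n_2\text{ on }E\\ \partial\n_2=vy}}\w(\m)\w(\n_2)\,1_{\{\text{the cluster of $v$ in $\m+\n_2$ misses }\pi\}}.
\]
Fix $\pi$ with $v\notin\pi$. It remains to show that $D_\pi^2\le q_\pi(v,y)Q_\pi(v,y)$.

Let $F_0:=E(\Lambda\setminus\pi)$, so that $F_0\subset F\subset E$. We sum over the vertex set $U$ of the cluster of $v$. It satisfies $v\in U\subset\Lambda\setminus\pi$, and $y\in U$ by parity. Let $\theta(U)$ be the sum of $\w(\m_1)\w(\m_2)$ over the pairs of currents on $E(U)$ such that $\partial\m_1=\emptyset$, $\partial\m_2=vy$, and $\m_1+\m_2$ connects all vertices of $U$. For an edge set $F'$ containing $F_0$, let
\[
r_{F'}(U):=\frac{Z_{F'\cap E(\Lambda\setminus U)}}{Z_{F'}}.
\]
When the cluster is $U$, both currents vanish on the edges leaving $U$, and outside $U$ they are arbitrary currents without sources. Since $E(U)\subset F_0$, the weight inside $U$ is $\theta(U)$ whether the currents live on $F_0$, on $F$ or on $E$. Consequently,
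\begin{align*}
D_\pi&=\sum_U\theta(U)\,r_F(U)\,r_E(U),\\
q_\pi(v,y)&=\sum_U\theta(U)\,r_E(U)^2,\\
Q_\pi(v,y)&=\sum_U\theta(U)\,r_{F_0}(U)^2,
\end{align*}
where each sum runs over the sets $U\subset\Lambda\setminus\pi$ containing $v$ and $y$. The last line is the decomposition of $Z_{F_0}Z_{F_0}^{vy}/Z_{F_0}^2$ according to the cluster of $v$.

Let $H$ be the set of edges of $F_0$ which meet $U$. Then $F\cap E(\Lambda\setminus U)\subset F\setminus H$, and \eqref{ratio} gives
\[
r_F(U)\le\frac{Z_{F\setminus H}}{Z_F}\le\frac{Z_{F_0\setminus H}}{Z_{F_0}}=r_{F_0}(U).
\]
The Cauchy--Schwarz inequality now yields $D_\pi^2\le q_\pi(v,y)Q_\pi(v,y)$.
\end{proof}

\subsection{A decomposition at the first intersection}\label{s:first}

For $T\subset\Lambda$ and $v\notin T$, let
\[
h_T(v;z,t):=\W^{zt,\emptyset}\big[v\in\cC(z),\ \cC(z)\cap T=\emptyset\big].
\]
A cluster which joins $z$ to $t$ through $v$ has two arms issued from $v$. The next lemma says that, on average, these two arms avoid $T$ at least as easily as two independent ones.

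\begin{lemma}\label{l:two}
For any $B\subset\Lambda$,
\[
\sum_{z,t\in B}h_T(v;z,t)\ge\Big(\sum_{y\in B}q_T(v,y)\Big)^2.
\]
\end{lemma}

\begin{proof}
Let $\cS$ be the set of vertices which are not connected to $T$ in $\n_1+\n_2$. For $U\subset\Lambda\setminus T$, the event $\{\cS=U\}$ depends only on the edges outside $E(U)$, and it forces both currents to vanish on the edges leaving $U$. On this event, the currents inside $U$ are thus constrained only by their sources. The events which define $q_T(v,y)$ and $h_T(v;z,t)$ require all sources to lie in $\cS$.

Write $\mathbb E$ for the expectation under the probability measure $\W^{\emptyset,\emptyset}$. Summing over the values of $\cS$, and applying \eqref{switch} to the graph induced on $\cS$ for the second identity, we get
\[
q_T(v,y)=\mathbb E\big[S_{\cS}(v,y)\big],\qquad h_T(v;z,t)=\mathbb E\big[S_{\cS}(z,v)\,S_{\cS}(v,t)\big].
\]
The lemma is Jensen's inequality for the random variable $\sum_{y\in B}S_\cS(v,y)$.
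\end{proof}

We now let a backbone from $x$ to $y$ run until it hits an independent cluster.

\begin{lemma}\label{l:first}
For all $x,y,z,t\in\Lambda$,
\[
\sum_{u,v}K_{u,v}\sum_{\pi\in\cP(x,u):\ v\notin\pi}\rho(\pi)\,Q_\pi(v,y)\,h_\pi(v;z,t)\le e^\kappa\,S_\Lambda(x,y)\,S_\Lambda(z,t).
\]
\end{lemma}

\begin{proof}
Fix $U\subset\Lambda$. Consider the triples $(u,v,\pi)$ such that
\[
K_{u,v}>0,\qquad\pi\in\cP(x,u),\qquad y\notin\pi,\qquad\pi\cap U=\emptyset,\qquad v\in U.
\]
Let $\n$ be a current with sources $xy$. If $\Gamma(\n)$ begins with $\pi v$, then $\pi v$ is the backbone stopped at its first visit to $U$. The events $\{\Gamma(\n)\text{ begins with }\pi v\}$ are therefore disjoint for distinct triples. By Lemma \ref{l:backbone} (i),
\[
\sum_{(u,v,\pi)}\rho(\pi v)\,S_{E\setminus\overline{\pi v}}(v,y)\le S_\Lambda(x,y).
\]
Every edge of $\overline{\pi v}$ meets $\pi$, so $S_{E\setminus\overline{\pi v}}(v,y)\ge Q_\pi(v,y)$ by Griffiths' inequalities. We also use Lemma \ref{l:backbone} (ii), and the fact that $Q_\pi(v,y)=0$ when $y\in\pi$. This gives
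\[
\sum_{u,v}K_{u,v}\sum_{\pi\in\cP(x,u):\ v\notin\pi}\rho(\pi)\,Q_\pi(v,y)\,1_{\{v\in U,\ U\cap\pi=\emptyset\}}\le e^\kappa S_\Lambda(x,y).
\]
Finally we take $U=\cC(z)$ and integrate with respect to $\W^{zt,\emptyset}$, whose total mass is $S_\Lambda(z,t)$.
\end{proof}

\subsection{Intersection probabilities: proof of Theorem \ref{t:inter}}\label{s:end}

Let $\Sigma:=\sum_{x,y}\psi(x,y)S_\Lambda(x,y)$. Denote by $m$ the measure which gives mass $K_{u,v}\rho(\pi)$ to each quadruple $(x,u,v,\pi)$ with $\pi\in\cP(x,u)$ and $v\notin\pi$. For such a quadruple, define
\[
X:=\sum_{y\in B_v}q_\pi(v,y),\qquad Y:=\sum_{y\in B_v}\psi(x,y)\,Q_\pi(v,y).
\]
By \eqref{hyp-f} and the bound $Q_\pi\le S_\Lambda$,
\[
\sum_yf(x,u,v,y)\,q_\pi(v,y)\le\psi(x,u)X,\qquad\sum_yf(x,u,v,y)\,Q_\pi(v,y)\le\min\{a\,\psi(x,u),\,Y\}.
\]
The last minimum is at most $(a\,\psi(x,u)\,Y)^{1/2}$. By the Cauchy--Schwarz inequality,
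\[
\sum_yf(x,u,v,y)\sqrt{q_\pi(v,y)Q_\pi(v,y)}\le a^{1/4}\,\psi(x,u)^{3/4}\,(X^2Y)^{1/4}.
\]
Lemma \ref{l:mean} and H\"older's inequality then give
\begin{equation}\label{holder}
\sum_{x,u,v,y}K_{u,v}\,N(x,u;v,y)\,f(x,u,v,y)\le a^{1/4}\Big(\int\psi(x,u)\,dm\Big)^{3/4}\Big(\int X^2Y\,dm\Big)^{1/4}.
\end{equation}

For the first integral, Lemma \ref{l:backbone} (i) gives
\begin{equation}\label{int1}
\int\psi(x,u)\,dm\le\kappa\sum_{x,u}\psi(x,u)S_\Lambda(x,u)=\kappa\,\Sigma.
\end{equation}
For the second, we bound $X^2$ by Lemma \ref{l:two}. As $B_v\subset B_y^*$ whenever $y\in B_v$, we have
\[
X^2Y\le\sum_y\psi(x,y)\sum_{z,t\in B^*_y}Q_\pi(v,y)\,h_\pi(v;z,t).
\]
The range of summation on the right no longer depends on $(u,v,\pi)$. We may thus apply Lemma \ref{l:first} for each fixed $(x,y,z,t)$, and we obtain
\begin{equation}\label{int2}
\int X^2Y\,dm\le e^\kappa\sum_{x,y}\psi(x,y)S_\Lambda(x,y)\sum_{z,t\in B_y^*}S_\Lambda(z,t)\le e^\kappa\,b\,\Sigma.
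\end{equation}
By \eqref{int1} and \eqref{int2}, the right-hand side of \eqref{holder} is at most $\kappa^{3/4}e^{\kappa/4}(ab)^{1/4}\Sigma$. This proves Theorem \ref{t:inter}. \hfill$\Box$

\end{document}
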